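# Smoothing a Wrapped Gaussian Free Field: The Posterior Scaling Limit at Every Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** A planar Gaussian free field observed modulo one cannot always be recovered. Above a Kosterlitz–Thouless type transition, its macroscopic observables retain a non-degenerate conditional distribution, for which previous work gives only bounds, valid at high temperature. We identify this distribution. For free boundary conditions, every temperature and arbitrary i.i.d. phase noise, the posterior centred at its mean converges in probability to a deterministic multiple of the Neumann Gaussian free field, and the posterior mean converges to an independent free field. This is a quenched scaling limit for the randomly shifted integer-valued free field and the random-phase sine-Gordon model on the Nishimori line, transition point included. We also show that the optimal error is approached by applying a linear Gaussian smoother to scores computed on finite blocks. The proof combines the score representation of the posterior mean with subadditivity and the FKG inequality, and it requires no small parameter.

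## 1 Introduction

Gaussian Markov random fields are the spatial counterpart of linear Gaussian state-space models. When such a field is observed linearly with Gaussian noise, its conditional distribution is Gaussian and smoothing amounts to solving a linear system. In interferometry and related applications, however, the field is observed only modulo a period. The conditional distribution is then a Gibbs measure on integer height functions, in a random environment determined by the data.

Garban and Sepúlveda (2024) studied this problem for the two-dimensional discrete Gaussian free field $\phi$ observed through $e^{iT\phi}$. They proved that macroscopic averages of $\phi$ can be recovered consistently when $T$ is small and cannot when $T$ is large. In the second regime they bounded the conditional variance from below by extending the method of Fröhlich and Spencer (1981). Their results leave open what the conditional distribution converges to, whether its variance converges, and what happens at intermediate temperatures.

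We answer these questions for free boundary conditions. At every temperature, the prior variance $s$ splits into two deterministic parts, $a$ and $s-a$. Given typical data, the smoothing error converges to a free field of variance $a$. The smoothed estimate converges to an independent free field of variance $s-a$. The same holds when the phases are corrupted by i.i.d. noise with an arbitrary law. The constant $a$ is the infimum of explicit finite-block quantities, and each of them is the asymptotic error of a smoother that uses only local scores and a linear solve.

Scaling limits of integer-valued height functions have recently been obtained for models without disorder. Bauerschmidt, Park and Rodriguez (2024) treat the discrete Gaussian model at high temperature by renormalization. The preprint OpenAI (2026) covers the whole rough phase of that model, and Duminil-Copin, Kozlowski, Lammers and Manolescu (2026) treat a range of six-vertex models. These results do not apply to our posterior, which for fixed data is invariant neither under lattice symmetries nor under a change of sign. Dario, van Engelenburg and Garban (2026) study delocalization in the presence of disorder. In physics, Bayesian lattice problems have been analysed by replica methods (Nahum and Jacobsen, 2025). For a related integer-valued decoding problem, Temkin, Weinstein, Fan, Podolsky and Altman (2025) postulate that a Gaussian effective theory describes the entire non-decodable phase. We prove the analogous statement for the wrapped free field.

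Several of our tools are known. Writing a posterior mean through the score of the marginal likelihood goes back to Robbins (1956). Masreliez (1975) uses this formula, and the companion formula for the covariance, in filtering. Buccheri, Bormetti, Corsi and Lillo (2026) insert tractable non-Gaussian scores into the linear Gaussian smoothing recursions, and our block smoother is a spatial construction of that type. Its linear step is the Poisson solve of least-squares phase unwrapping (Ghiglia and Romero, 1994). Subadditive quantities on boxes are standard in homogenization (Armstrong and Smart, 2016; Dario, 2019). We also use contiguity (Le Cam, 1960) and the splitting of a function into positive and negative parts from the theory of Dirichlet forms (Beurling and Deny, 1958).

Section 2 sets up the model and constructs the block smoothers. Section 3 states the limit theorem and the three steps leading to it. Section 4 concludes. All proofs are in the appendices.

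## 2 Methodology

### 2.1 The wrapped free field

Let $\Lambda\subset\mathbb Z^2$ be a finite rectangle, with nearest-neighbour edges oriented in the positive coordinate directions. We write $\nabla$ for the discrete gradient, $\nabla^*$ for its adjoint under the Euclidean products $\langle\cdot,\cdot\rangle$, and $G_\Lambda$ for the pseudoinverse of $\nabla^*\nabla$. Fix $s>0$ and a probability measure $q$ on $\mathbb T=\mathbb R/\mathbb Z$. The model is

$$
\phi\sim N(0,sG_\Lambda),\qquad y_x=\phi_x+\vartheta+\eta_x \pmod 1,\quad x\in\Lambda. \tag{2.1}
$$

The field $\phi$ sums to zero, and the mean level $\vartheta$ is uniform on $\mathbb T$. The $\eta_x$ are i.i.d. with law $q$, and $\phi,\vartheta,\eta$ are independent.

Let $q_t$ be the periodic extension to $\mathbb R$ of the law of $t-\eta_x$. As measures on $\mathbb R\times\mathbb T$, we have $d\psi\,\mathbb P(\psi+\eta_x\in dt)=q_t(d\psi)\,dt$. The posterior of $\psi=\phi+\vartheta$, taken modulo integer constants, is therefore proportional to

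$$
\exp\Big(-\frac{\|\nabla\psi\|^2}{2s}\Big)\prod_{x\in\Lambda}q_{y_x}(d\psi_x). \tag{2.2}
$$

For $q=\delta_0$ this is the integer-valued free field with shifted fibres $y_x+\mathbb Z$. It is the free-boundary model of Garban and Sepúlveda (2024), with $s=T^2/(4\pi^2)$. They root the field at a vertex $o$, which amounts to observing $y-y_o$ and gives the same posterior for $\nabla\phi$. For a von Mises law $q$, Eq. (2.2) is the sine-Gordon model with potential $z\sum_x\cos 2\pi(\psi_x-y_x)$. In both cases the disorder $y$ is generated by the model itself, which is the Nishimori condition.

We now fix the scaling. For an integer $k\ge1$, let $U_k=[0,k]\times[0,1]$ and $\Lambda_{n,k}=\{0,\dots,kn-1\}\times\{0,\dots,n-1\}$. Our results concern $U=U_1$ and $\Lambda_n=\Lambda_{n,1}$, and the longer rectangles serve as a tool. For functions on $U_k$ and a lattice field $\psi$, set

$$
f^n(x)=f\Big(\frac{x+(\frac12,\frac12)}{n}\Big),\qquad \psi[f]=n^{-2}\langle\psi,f^n\rangle,\qquad \mathcal D(u,h)=\int_{U_k}\nabla u\cdot\nabla h .
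$$

We abbreviate $\mathcal D(h,h)$ to $\mathcal D(h)$, and likewise for other forms. Smooth functions are smooth up to the boundary.

Let $e_j\propto\cos(\pi j_1x_1)\cos(\pi j_2x_2)$, $j\in\mathbb N_0^2$, be the orthonormal cosine basis of $L^2(U)$. Put

$$
\lambda_j=\pi^2|j|^2,\qquad f_j=\int_U fe_j,\qquad \mathcal G(f)=\sum_{j\ne0}f_j^2/\lambda_j .
$$

The Neumann free field of variance $a$ is the law $\gamma_a$ of independent $N(0,a/\lambda_j)$ coordinates, $j\neq0$. For every $\alpha>0$ it is carried by the sequence space $H^{-\alpha}$ with squared norm $\sum_j\lambda_j^{-\alpha}\psi_j^2$.

For $j\in\{0,\dots,n-1\}^2$, the vectors $e_j^n/n$ are orthonormal eigenvectors of $n^2\nabla^*\nabla$ on $\Lambda_n$. Their eigenvalues satisfy

$$
\lambda_{j,n}=4n^2\sum_{i=1}^2\sin^2\frac{\pi j_i}{2n}\ \ge\ 4|j|^2,\qquad \lambda_{j,n}\to\lambda_j .
$$

We identify a lattice field of sum zero with its coefficients $\psi[e_j]$ for these $j\ne 0$, completed by zeros. The coefficients of $\phi$ are independent $N(0,s/\lambda_{j,n})$.

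The same diagonalization on $U_k$ gives $\mathbb E\,\phi[f]^2\le \frac14 sk^2n^{-2}\|f^n\|^2$. Let $f$ be Riemann integrable with $\int f=0$, and let $h_M$ be the cosine polynomial for which $-\Delta h_M$ is the $M$-th partial sum of the cosine series of $f$. Summation by parts and the preceding bound yield, for every smooth $u$,

$$
\lim_{M}\limsup_n\mathbb E\big(\phi[f]-\langle\nabla h_M^n,\nabla\phi\rangle\big)^2=0,\qquad \lim_M\mathcal D(h_M,u)=\int fu . \tag{2.3}
$$

### 2.2 Score representation of the smoother

Let $m(y)=\mathbb E[\phi\mid y]$ be the exact smoother, and let $r=\nabla(\phi-m(y))$ be the gradient of its error. For $h\in\mathbb R^\Lambda$, define

$$
L(h)=\log\mathbb E\big[e^{\langle\nabla h,r\rangle}\mid y\big].
$$

**Proposition 1.** *The density $p$ of $y$ is smooth and positive. With the score $S_\Lambda=\partial\log p/\partial y$,*

$$
m(y)=-s\,G_\Lambda S_\Lambda(y). \tag{2.4}
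$$

*Moreover, for $u,h\in\mathbb R^\Lambda$,*

$$
\frac{d}{dt}L(h+tu)\Big|_{t=0}=\big\langle\nabla u,\ s\nabla h+\nabla m(y-sh)-\nabla m(y)\big\rangle. \tag{2.5}
$$

The proof is in Appendix A. By Eq. (2.5), the whole conditional distribution is determined by the response of the smoother to deterministic shifts of the data.

### 2.3 Block-score smoothers

To compare different rectangles, we build all the fields from one white noise. Let $\epsilon$ be i.i.d. $N(0,s)$ on the edges of $\mathbb Z^2$, and let $\eta$ be i.i.d. with law $q$ on the sites. On each rectangle $\Lambda$, decompose

$$
\epsilon|_\Lambda=\nabla\phi+\epsilon^\perp,\qquad \phi=G_\Lambda\nabla^*(\epsilon|_\Lambda).
$$

Then $\phi\sim N(0,sG_\Lambda)$, and it is independent of the divergence-free part $\epsilon^\perp$. Let $\mathcal F_\Lambda$ be generated by $\epsilon^\perp$ and $(\epsilon+\nabla\eta)|_\Lambda$ modulo one. Equivalently, it is generated by $\epsilon^\perp$ and $\nabla y$ modulo one. These $\sigma$-fields have three properties.

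First, conditioning $(\phi,\eta|_\Lambda)$ on $\mathcal F_\Lambda$ is the same as conditioning it on $y$. Indeed, $\epsilon^\perp$ is independent of $(\phi,\eta)$. So is any single coordinate of $y$, and this coordinate together with $\nabla y$ determines $y$. In particular, $r=\epsilon|_\Lambda-\mathbb E[\epsilon|_\Lambda\mid\mathcal F_\Lambda]$.

Second, $\mathcal F_Q\subset\mathcal F_\Lambda$ when $Q\subset\Lambda$, because a divergence-free field on $Q$ remains divergence-free when extended by zero.

Third, disjoint rectangles involve independent families of variables $(\epsilon,\eta)$.

Now tile $\mathbb Z^2$ by $\ell\times\ell$ blocks, retain the blocks $Q$ contained in $\Lambda$, and set

$$
\rho=\epsilon|_\Lambda-\mathbb E\Big[\epsilon|_\Lambda\ \Big|\ \bigvee_Q\mathcal F_Q\Big].
$$

Inside each block, $\rho$ is the error field $r$ of that block. On all other edges it equals $\epsilon$. Applying Eq. (2.4) to each block gives $G_\Lambda\nabla^*\rho=\phi-m^{(\ell)}$, where

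$$
m^{(\ell)}=-s\,G_\Lambda\sum_Q S_Q\big(y|_Q+G_Q\nabla^*(\epsilon^\perp|_Q)\big). \tag{2.6}
$$

We call $m^{(\ell)}$ the block-score smoother. It is Eq. (2.4) with the exact score replaced by a sum of local scores. It is a randomized estimator, since $\epsilon^\perp$ is independent of $(\phi,y)$ and can be simulated. For fixed $\ell$ it requires $O(n^2)$ evaluations of one fixed function and $O(n^2\log n)$ further operations.

For smooth $h$ on $U_k$, write $R_n(h)=\langle\nabla h^n,r\rangle$, with $r$ computed on $\Lambda_{n,k}$. Taking $k=1$ and $h=x_1$, define

$$
b_\ell=\mathbb E\,R_\ell(x_1)^2+\frac s\ell,\qquad a=a(s,q)=\inf_{\ell\ge1}b_\ell . \tag{2.7}
$$

Since $b_1=s$, we have $0\le a\le s$.

**Proposition 2.** *We have $b_\ell\to a$. For every $k$ and $\ell$ and every smooth $h$ on $U_k$,*

$$
\mathbb E\,R_n(h)^2+\mathbb E\langle\nabla h^n,\rho-r\rangle^2=\mathbb E\langle\nabla h^n,\rho\rangle^2\longrightarrow b_\ell\,\mathcal D(h). \tag{2.8}
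$$

*In particular, $\limsup_n\mathbb E R_n(h)^2\le a\mathcal D(h)$. If $u$ is affine, then $\mathbb E R_n(u)^2\to a\mathcal D(u)$.*

The proof is in Appendix B.

## 3 Asymptotic analysis

### 3.1 The limit of the posterior

**Theorem 1.** *Let $s>0$, let $q$ be any probability measure on $\mathbb T$, and let $a$ be given by Eq. (2.7). For model (2.1) on $\Lambda_n$ and every $\alpha>0$, the following hold as $n\to\infty$.*

1. *The conditional law of $\phi-m(y)$ given $y$ converges weakly on $H^{-\alpha}$, in probability, to $\gamma_a$.*
2. *The pair $(m(y),\phi-m(y))$ converges in law on $H^{-\alpha}\times H^{-\alpha}$ to $\gamma_{s-a}\otimes\gamma_a$.*
3. *For every continuous $f$ on $U$, the conditional law of $(\phi-m(y))[f]$ converges weakly, in probability, to $N(0,a\mathcal G(f))$. Moreover, $\operatorname{Var}(\phi[f]\mid y)\to a\mathcal G(f)$ in $L^1$.*

The theorem follows from the next three propositions, and its proof is completed in Appendix F.

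### 3.2 From conditional variances to conditional laws

**Proposition 3.** *Let $u$ and $h$ be smooth on $U_k$, with $\mathbb E R_n(u)^2\to a\mathcal D(u)$ and $\mathcal D(u,h)=0$. Then*

$$
\mathbb E\,\Big|\,\mathbb E\big[e^{iR_n(u+h)}\mid y\big]-e^{-a\mathcal D(u)/2}\,\mathbb E\big[e^{iR_n(h)}\mid y\big]\Big|\longrightarrow0 .
$$

The proof is in Appendix C. By Eq. (2.8), the hypothesis says that in the direction $u$ the exact smoother is close to a block smoother. The response of a block smoother to a shift of the data obeys a law of large numbers, and Eq. (2.5) turns a linear response into a Gaussian law.

### 3.3 The mean level

The FKG inequality concerns the heights $\phi+\vartheta$, so we must also control the posterior of $\vartheta$. When $a>0$, the mean level is asymptotically uniform and independent of the macroscopic field, given the data.

**Proposition 4.** *Suppose $a>0$. For every integer $\kappa\ne0$ and every cosine polynomial $f$ on $U$ with mean zero,*

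$$
\mathbb E\,\Big|\,\mathbb E\big[e^{2\pi i\kappa\vartheta+i\phi[f]}\mid y\big]\Big|\longrightarrow0 .
$$

The proof is in Appendix D. If the level of a square were partly known, then so would be the difference of levels, modulo one, between the two ends of a long rectangle. Proposition 3 gives that difference an independent Gaussian component with large variance, which rules this out.

### 3.4 From affine to general directions

Subadditivity identifies the variance only in affine directions. The remaining step shows that data outside the blocks give no first-order gain in any other direction.

**Proposition 5.** *For every cosine polynomial $h$ on $U$, $\mathbb E R_n(h)^2\to a\mathcal D(h)$.*

The proof is in Appendix E. It uses a regularized Fisher information $I$ for translations of the limiting posterior. Up to errors that vanish with the regularization, we show that $I\ge\mathcal D/a$, with equality for affine $u$. The FKG inequality gives $I(u_+)+I(u_-)\le I(u)$. Equality must then also hold for $u_+$, and such functions span a dense subspace.

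### 3.5 Efficiency and confidence bands

**Corollary 1.** *Let $f$ be continuous and non-constant on $U$.*

1. *Every sequence of estimators $\hat\phi_n$ of $\phi[f]$, possibly randomized, satisfies $\liminf_n\mathbb E(\hat\phi_n-\phi[f])^2\ge a\mathcal G(f)$. If $a>0$, then for every $\delta>0$,*
$$
\limsup_n\mathbb P\big(|\hat\phi_n-\phi[f]|\le\delta\big)\le\mathbb P\big(|N(0,a\mathcal G(f))|\le\delta\big).
$$
2. *The error $(\phi-m^{(\ell)})[f]$ converges in law to $N(0,b_\ell\mathcal G(f))$, together with its second moment.*

The proof is in Appendix F. Since $b_\ell\to a$, the block-score smoothers come arbitrarily close to the optimal error. Gaussian bands with variance $b_\ell\mathcal G(f)$ around $m^{(\ell)}[f]$ have asymptotically exact coverage.

*Remark 1.* The constant $a(s,q)$ is nondecreasing in $s$. To see this, write a field of variance $s'>s$ as a sum of independent fields of variances $s$ and $s'-s$. Revealing the second can only lower the error in Eq. (2.7). Revealing $\eta$ shows in the same way that $a(s,q)\ge a(s,\delta_0)$.

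For $q=\delta_0$ and smooth non-zero $f$ of mean zero, Garban and Sepúlveda (2024, Theorem 1.2) prove that $\phi[f]$ has a consistent estimator for small $s$ and has none for large $s$. By Theorem 1 and Corollary 1, $a(s,\delta_0)=0$ for small $s$, and $a(s,q)>0$ for large $s$ and every $q$. Theorem 1 covers both regimes and the threshold between them.

*Remark 2.* We have $a<s$ unless $q$ is uniform. Indeed, $b_2\le s$, and by Eq. (2.4) equality would make the density $p$ on $\Lambda_2$ constant in the direction $x_1$. Then $\mathbb E e^{2\pi i\kappa(y_x-y_{x'})}$ would vanish for horizontal neighbours $x,x'$ and all integers $\kappa\ne0$. This expectation is a positive multiple of $|\hat q(\kappa)|^2$.

## 4 Conclusions

The posterior of a wrapped free field is a disordered, non-Gaussian Gibbs measure. We have shown that at macroscopic scales it is Gaussian at every temperature, with a covariance that does not depend on the data. A single constant determines the smoothing uncertainty, the fluctuations of the smoothed estimate and the efficiency bound. Local scores followed by a linear solve come arbitrarily close to that bound.

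Two questions are not settled here. The first concerns Dirichlet and periodic boundary conditions. Our lower bound uses the fact that a free-boundary rectangle carries less information than any rectangle containing it, and this comparison is not available in those cases. The second concerns the constant itself. We obtain no rate for $b_\ell\to a$, and we do not determine the value of $a$ at the threshold.

# Appendix

## A Proof of Proposition 1

Choose lifts of $y$ and $\eta$ to $\mathbb R^\Lambda$. For a constant $c>0$,

$$
p(y)=c\int\sum_{w\in\mathbb Z^\Lambda/\mathbb Z\mathbf 1}\exp\Big(-\frac{\|\nabla(y-\eta+w)\|^2}{2s}\Big)\,q^{\otimes\Lambda}(d\eta).
$$

The series and all its derivatives converge locally uniformly, so $p$ is smooth and positive. It is invariant under adding a constant to $y$. Expanding the square gives

$$
\frac{p(y-sh)}{p(y)}=\mathbb E\Big[\exp\Big(\langle\nabla h,\nabla\phi\rangle-\frac s2\|\nabla h\|^2\Big)\,\Big|\,y\Big].
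$$

Differentiating at $h=0$ yields $-sS_\Lambda=\nabla^*\nabla m$, which is Eq. (2.4). The same identity can be written as

$$
L(h)=\log p(y-sh)-\log p(y)+\frac s2\|\nabla h\|^2-\langle\nabla h,\nabla m(y)\rangle .
$$

The derivative of the first term in the direction $u$ is $\langle\nabla u,\nabla m(y-sh)\rangle$. This proves Eq. (2.5). ∎

## B Proof of Proposition 2

The field $\rho-r$ is $\mathcal F_\Lambda$-measurable and $\mathbb E[r\mid\mathcal F_\Lambda]=0$. This gives the equality in Eq. (2.8).

Regard $\xi\in\mathbb R^2$ as the edge field equal to $\xi_i$ in direction $i$. On a block, the quadratic form $\xi\mapsto\mathbb E\langle\xi,r\rangle^2$ is invariant under the symmetries of the square. It therefore equals $(\ell^2b_\ell-s\ell)|\xi|^2$.

The restrictions of $\rho$ to the blocks and to the remaining single edges are centred and independent. On and next to a block, $\nabla h^n=\xi/n+O(n^{-2})$, where $\xi$ is the continuum gradient of $h$ at that block. The block contributes $n^{-2}(\ell^2b_\ell-s\ell)|\xi|^2+O(n^{-3})$ to the variance. The $\ell$ horizontal and $\ell$ vertical edges leaving it in the positive directions contribute $n^{-2}s\ell|\xi|^2+O(n^{-3})$. Boundary corrections involve $O(n)$ edges and total $O(n^{-1})$. The resulting Riemann sum converges to $b_\ell\mathcal D(h)$, which proves Eq. (2.8).

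Taking $k=1$ and $h=x_1$ gives $\limsup_nb_n\le b_\ell$ for every $\ell$. Hence $b_n\to a$.

Finally, let $u$ be affine on $U_k$ with gradient $\xi$. The square $\Lambda_{kn}$ consists of $k$ translates of $\Lambda_{n,k}$, joined by fewer than $k^2n$ edges. Conditioning only on the $\sigma$-fields of these translates can only increase the error, so

$$
\big(k^2n^2b_{kn}-skn\big)|\xi|^2\le kn^2\,\mathbb E R_n(u)^2+sk^2n|\xi|^2 .
$$

Therefore $\liminf_n\mathbb E R_n(u)^2\ge ak|\xi|^2=a\mathcal D(u)$. ∎

## C Proof of Proposition 3

For smooth $v$, let $\sigma_v$ replace $\epsilon|_\Lambda$ by $\epsilon|_\Lambda+\nabla v^n$ and leave $\eta$ unchanged. The Gaussian change of measure and the Cauchy–Schwarz inequality give

$$
\mathbb E|X\circ\sigma_v|\le e^{\|\nabla v^n\|^2/(2s)}\,(\mathbb EX^2)^{1/2}, \tag{C.1}
$$

and $\|\nabla v^n\|^2\to\mathcal D(v)$.

**Response of the block smoother.** Fix $\ell$. On a block $Q$, with $m_Q$ its exact smoother,

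$$
\rho=\nabla G_Q\nabla^*\epsilon-\nabla m_Q(G_Q\nabla^*\epsilon+\eta).
$$

The function $m_Q$ is smooth on a compact torus. The first and second derivatives of $\rho$ with respect to $\epsilon$ are thus bounded by a constant independent of $(\epsilon,\eta)$ and $n$. The entries of $\nabla u^n$ and $\nabla v^n$ are $O(n^{-1})$, so Taylor's formula gives

$$
\langle\nabla u^n,\rho\circ\sigma_v-\rho\rangle=\Big\langle\nabla u^n,\frac{\partial\rho}{\partial\epsilon}\nabla v^n\Big\rangle+O(n^{-1}).
$$

The leading term is a sum of $O(n^2)$ independent terms of size $O(n^{-2})$, so its variance tends to zero. By Gaussian integration by parts and the orthogonality of $\rho$ and $\epsilon-\rho$, its mean is

$$
\frac1s\,\mathbb E\big[\langle\nabla u^n,\rho\rangle\langle\nabla v^n,\epsilon\rangle\big]=\frac1s\,\mathbb E\big[\langle\nabla u^n,\rho\rangle\langle\nabla v^n,\rho\rangle\big].
$$

This tends to $b_\ell\mathcal D(u,v)/s$, by polarization of Eq. (2.8).

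**Response of the exact smoother.** The hypothesis and Eq. (2.8) imply $\mathbb E\langle\nabla u^n,\rho-r\rangle^2\to(b_\ell-a)\mathcal D(u)$. Using Eq. (C.1),

$$
\limsup_n\mathbb E\Big|\langle\nabla u^n,r\circ\sigma_v-r\rangle-\frac{b_\ell}s\mathcal D(u,v)\Big|\le\big(1+e^{\mathcal D(v)/(2s)}\big)\sqrt{(b_\ell-a)\mathcal D(u)} .
$$

Letting $\ell\to\infty$ gives

$$
\langle\nabla u^n,r\circ\sigma_v-r\rangle\to\frac as\,\mathcal D(u,v)\quad\text{in }L^1. \tag{C.2}
$$

**Laplace transform.** We have $r\circ\sigma_v-r=\nabla v^n-\nabla m(y+v^n)+\nabla m(y)$. For real $t,\beta$, take $v=-s(tu+\beta h)$. Then Eq. (2.5) and Eq. (C.2) give

$$
\frac{d}{dt}L(tu^n+\beta h^n)=-\langle\nabla u^n,r\circ\sigma_v-r\rangle\to at\,\mathcal D(u)\quad\text{in }L^1 .
$$

By Eq. (C.1), the $L^1$ norms are bounded uniformly in $n$ and locally uniformly in $t$. Integrating in $t$,

$$
L(tu^n+\beta h^n)-L(\beta h^n)\to at^2\mathcal D(u)/2\quad\text{in }L^1. \tag{C.3}
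$$

**Characteristic function.** For $(t,\beta)\in\mathbb C^2$, put

$$
H_n(t,\beta)=\mathbb E\big[e^{tR_n(u)+\beta R_n(h)}\mid y\big]-e^{at^2\mathcal D(u)/2}\,\mathbb E\big[e^{\beta R_n(h)}\mid y\big].
$$

The Cauchy–Schwarz and Jensen inequalities give $\mathbb Ee^{R_n(v)}\le e^{2s\|\nabla v^n\|^2}$. Hence $H_n$ is bounded in $L^2$, uniformly in $n$ and locally uniformly on $\mathbb C^2$. At real arguments it tends to zero in probability by Eq. (C.3), and therefore in $L^1$.

Choose random variables $w_n$ of modulus one with $w_nH_n(i,i)=|H_n(i,i)|$. The entire functions $\mathbb E[w_nH_n(\cdot,\cdot)]$ are locally bounded and tend to zero on $\mathbb R^2$. By Montel's theorem and the identity theorem, they tend to zero on $\mathbb C^2$. Evaluating at $(i,i)$ proves the claim. ∎

## D Proof of Proposition 4

Let $\Lambda=\Lambda_n$, let $o$ be its lower left corner, and put

$$
W=\exp\big(i\phi[f]-2\pi i\kappa(\phi_o+\eta_o)\big).
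$$

Since $e^{2\pi i\kappa\vartheta+i\phi[f]}=e^{2\pi i\kappa y_o}W$, the quantity to be bounded is $c_n=\mathbb E\big|\mathbb E[W\mid\mathcal F_\Lambda]\big|$.

Fix $k\ge2$ and let $\Gamma=\Lambda_{n,k}$. Let $\Lambda'$ be the rightmost $n\times n$ square of $\Gamma$, and define $W'$ on $\Lambda'$ as $W$ is defined on $\Lambda$. Independence and Jensen's inequality give

$$
c_n^2=\mathbb E\big|\mathbb E[W\overline{W'}\mid\mathcal F_\Lambda\vee\mathcal F_{\Lambda'}]\big|\le\mathbb E\big|\mathbb E[W\overline{W'}\mid\mathcal F_\Gamma]\big| . \tag{D.1}
$$

Let $\psi$ be the free field of $\Gamma$. Restricting the decomposition of $\epsilon|_\Gamma$ to $\Lambda$ shows that $\phi=\psi|_\Lambda-\psi[\mathbf 1_U]+d$, where $d$ is $\mathcal F_\Gamma$-measurable. For large $n$ the vector $f^n$ sums to zero. Up to an $\mathcal F_\Gamma$-measurable factor of modulus one, $W$ therefore equals

$$
\exp\big(i\psi[(f+2\pi\kappa)\mathbf 1_U]-2\pi i\kappa(\psi_o+\eta_o)\big).
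$$

The analogous formula holds for $W'$. Differences of $\psi+\eta$ modulo one are $\mathcal F_\Gamma$-measurable. Hence $W\overline{W'}$ equals $e^{i\psi[g]}$ up to such a factor, where $g$ is $(f+2\pi\kappa)\mathbf 1_U$ minus its translate by $(k-1,0)$. Note that

$$
\int g=0,\qquad \int g\,x_1=-2\pi\kappa(k-1).
$$

Let $h_M$ be associated with $g$ as in Eq. (2.3). Decompose $h_M=u+h$, where $u=\mathcal D(h_M,x_1)\,x_1/k$. Then $\mathcal D(u,h)=0$ and $\mathcal D(u)=\mathcal D(h_M,x_1)^2/k$. By Propositions 2 and 3,

$$
\limsup_n\mathbb E\big|\mathbb E[e^{i\langle\nabla h_M^n,\nabla\psi\rangle}\mid\mathcal F_\Gamma]\big|\le\exp\Big(-\frac{a\,\mathcal D(h_M,x_1)^2}{2k}\Big).
$$

Letting $M\to\infty$ and using Eq. (D.1), we obtain

$$
\limsup_nc_n^2\le\exp\big(-2\pi^2\kappa^2a(k-1)^2/k\big).
$$

The claim follows as $k\to\infty$. ∎

## E Proof of Proposition 5

If $a=0$, the claim follows from Proposition 2, so assume $a>0$. It suffices to prove that $\mathbb E\operatorname{Var}(\phi[f]\mid y)\to a\mathcal G(f)$ for every cosine polynomial $f$. We show that every subsequence has a further subsequence along which this holds.

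### E.1 A limiting posterior

Let $\tau=(R_n(x_1),R_n(x_2))$. Let $\nu_n$ be the conditional law, given $y$, of $\vartheta$, $\tau$ and the coefficient sequence of $\phi$, in the product topology. The mean measures are tight, so along a subsequence $\nu_n$ converges in law to a random probability measure $\nu$.

Let $(\vartheta,\tau,\Phi)$ have conditional law $\nu$ given $\nu$, and write $\Phi[f]=\sum_{j\ne0}f_j\Phi_j$. Unconditionally, $\Phi\sim\gamma_s$. Fourth moments are bounded, so for cosine polynomials $f$,

$$
C(f):=\mathbb E\operatorname{Var}(\Phi[f]\mid\nu)=\lim_n\mathbb E\operatorname{Var}(\phi[f]\mid y)\le a\mathcal G(f). \tag{E.1}
$$

The inequality comes from Proposition 2. We must prove its reverse.

Set $\chi_j=\int_U x\,e_j(x)\,dx\in\mathbb R^2$. Almost surely, under $\nu$:

- **(a)** $\vartheta$ is uniform and independent of $\Phi$;
- **(b)** $\tau$ is $N(0,a\,\mathrm{Id})$ and independent of $(\Phi_j-\chi_j\cdot\tau)_{j\neq0}$.

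Both are identities between characteristic functions. At fixed arguments, the discrepancy in each identity is a bounded continuous function of the measure. It is thus enough to check, for rational arguments, that the discrepancy for $\nu_n$ tends to zero in $L^1$.

For (a), this is Proposition 4. For (b), consider a finite sum

$$
\sum_jf_j(\phi[e_j]-\chi_j\cdot\tau)=m(y)[f]+R_n(h)+o_{L^2}(1),\qquad h=\sum_jf_j\Big(\frac{e_j}{\lambda_j}-\chi_j\cdot x\Big).
$$

Since $\mathcal D(e_j,\xi\cdot x)=\lambda_j\,\xi\cdot\chi_j$, the function $h$ is $\mathcal D$-orthogonal to all affine functions. Proposition 3 with $u=\xi\cdot x$ then gives (b).

### E.2 The information form

Fix $K>0$ and $N\ge1$, and let $J_N=\{j:0<|j|\le N\}$. With independent standard normal variables $Z_j$, put

$$
Y=(\Phi_j+K^{-1/2}Z_j)_{j\in J_N}.
$$

Given $\nu$, this vector has a smooth positive density with score $\mathsf S=-\sqrt K\,\mathbb E[Z\mid\nu,Y]$. Its averaged information matrix is

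$$
I=\mathbb E[\mathsf S\mathsf S']=K\,\mathrm{Id}-K^2\,\mathbb E\operatorname{Cov}\big((\Phi_j)_{j\in J_N}\mid\nu,Y\big). \tag{E.2}
$$

For $f,g\in L^2(U)$, write $I_{K,N}(f,g)=\sum_{i,j\in J_N}f_iI_{ij}g_j$. This form is nonnegative and bounded by $K\|f\|_2\|g\|_2$.

Integration by parts gives $\mathbb E[(Y-\mathbb E[Y\mid\nu])\mathsf S']=-\mathrm{Id}$. Let $C_N$ be the matrix of $C$ on $J_N$. Taking a Schur complement gives the Cramér–Rao bound

$$
I\ge(C_N+K^{-1}\mathrm{Id})^{-1}. \tag{E.3}
$$

Together with Eq. (E.1), this implies

$$
I_{K,N}(v)\ge\mathcal E_{K,N}(v):=\sum_{j\in J_N}\frac{K\lambda_j}{aK+\lambda_j}\,v_j^2 . \tag{E.4}
$$

For $v\in H^1(U)$, monotone convergence gives $\lim_K\lim_N\mathcal E_{K,N}(v)=\mathcal D(v)/a$.

Now let $u=\xi\cdot x-c$, so that $u_j=\xi\cdot\chi_j$ for $j\neq 0$. By (b), given $\nu$, the vector $Y$ is the sum of $(\chi_j\cdot\tau)_j$ and a vector independent of $\tau$. Translating $Y$ by $(u_j)_j$ amounts to translating $\tau$ by $\xi$. Hence $\sum_ju_j\mathsf S_j=-\mathbb E[\xi\cdot\tau\mid\nu,Y]/a$, and Jensen's inequality gives

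$$
I_{K,N}(u)\le|\xi|^2/a=\mathcal D(u)/a. \tag{E.5}
$$

### E.3 The FKG inequality

We claim that for every $K>0$ and all nonnegative $f,g\in L^2(U)$,

$$
\limsup_{N\to\infty}I_{K,N}(f,g)\le K\int_U fg . \tag{E.6}
$$

The forms are bounded uniformly in $N$, and nonnegative cosine polynomials are dense among nonnegative $L^2$ functions. We may therefore assume that $f$ and $g$ are nonnegative cosine polynomials. Take $N$ large enough to include their frequencies. By Eq. (E.2), the claim becomes

$$
\liminf_{N\to\infty}\Big\{\mathbb E\operatorname{Cov}(\Phi[f],\Phi[g]\mid\nu,Y)+\frac{f_0g_0}K\Big\}\ge0. \tag{E.7}
$$

**A lattice version.** For $n>N$, let $\mathbb P'$ be model (2.1) with $\vartheta$ replaced by a real variable $\zeta\sim N(0,1/K)$. Add the observation $Y^n=(\phi[e_j]+K^{-1/2}Z_j)_{j\in J_N}$, and set $\psi=\phi+\zeta$. We first show that the expression in braces in Eq. (E.7) equals

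$$
\lim_n\mathbb E'\operatorname{Cov}'(\psi[f],\psi[g]\mid y,Y^n). \tag{E.8}
$$

Let $\omega$ be the $N(0,1/K)$ density. Let $X$ be a bounded continuous function of $\zeta$ and of the coefficients indexed by $J_N$. For a probability measure $\mu$ on the space of triples $(\vartheta,\tau,\Phi)$, define

$$
A_X(w)=\int\sum_{\zeta\in\vartheta+\mathbb Z}X(\zeta,\Phi)\,\omega(\zeta)\prod_{j\in J_N}\omega(w_j-\Phi_j)\,d\mu,
$$

$$
\mathcal M_X(\mu)=\int\Big(A_{X^2}-\frac{A_X^2}{A_1}\Big)dw .
$$

Bayes' formula gives $\mathbb E'\operatorname{Var}'(X\mid y,Y^n)=\mathbb E\,\mathcal M_X(\nu_n)$.

For each $w$, the integrand of $\mathcal M_X$ is continuous in $\mu$ and lies between $0$ and $\|X\|_\infty^2A_1(w)$. Also, $\int A_1\,dw$ is bounded and continuous in $\mu$. By generalized dominated convergence, $\mathcal M_X$ is bounded and continuous. Hence $\mathbb E\mathcal M_X(\nu_n)\to\mathbb E\mathcal M_X(\nu)$. By (a), this limit is $\mathbb E\operatorname{Var}(X(\zeta,\Phi)\mid\nu,Y)$, where $\zeta\sim N(0,1/K)$ is independent of $(\nu,\Phi,Y)$.

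The square root of an expected conditional variance is a seminorm dominated by the $L^2$ norm. By truncation, the convergence therefore extends to linear $X$, which are Gaussian with bounded variance. Since $\psi[f]=\phi[f]+\zeta f_0$, polarization gives Eq. (E.8).

**Completing the mass term.** Define $d\mathbb P''=D\,d\mathbb P'$ by

$$
D=\frac{e^{-KV/2}}{\mathbb E'e^{-KV/2}},\qquad V=\sum_{|j|>N}\Big(\phi[e_j]^2-\frac s{\lambda_{j,n}}\Big),
$$

where the sum runs over lattice frequencies. Jensen's inequality gives $\mathbb E'e^{-KV/2}\ge1$. For $t\ge0$ and standard normal $Z$, we have $\mathbb Ee^{-t(Z^2-1)}=e^t(1+2t)^{-1/2}\le e^{t^2}$. Hence, uniformly in $n$,

$$
\mathbb E'D^2\le\exp\Big(\frac{K^2s^2}{16}\sum_{|j|>N}|j|^{-4}\Big)=:1+\delta_N^2,\qquad\delta_N\to0. \tag{E.9}
$$

Parseval's identity gives $n^{-2}\|\psi\|^2=\zeta^2+\sum_{j\ne0}\phi[e_j]^2$. Under $\mathbb P''$, the law of $\psi$ given $(y,Y^n)$ is therefore proportional to

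$$
\exp\Big(-\frac{\|\nabla\psi\|^2}{2s}-\frac K{2n^2}\sum_x\psi_x^2+K\sum_{j\in J_N}Y^n_j\,\psi[e_j]\Big)\prod_xq_{y_x}(d\psi_x).
$$

We use the FKG inequality in the following form (Karlin and Rinott, 1980). Suppose that a probability density $w$, with respect to a product of $\sigma$-finite measures on $\mathbb R$, satisfies $w(\psi\vee\psi')\,w(\psi\wedge\psi')\ge w(\psi)\,w(\psi')$. Then increasing square-integrable functions have nonnegative covariance.

The condition holds here, because the mixed second derivatives of the exponent are nonnegative. Since $f,g\ge0$, it follows that

$$
\operatorname{Cov}''(\psi[f],\psi[g]\mid y,Y^n)\ge0 . \tag{E.10}
$$

**Removing the weight.** If $|X|\le M$, its expected conditional variance under either measure is the minimum mean square error over predictors bounded by $M$. The two minima differ by at most $4M^2\,\mathbb E'|D-1|\le4M^2\delta_N$.

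Now take $X=\psi[f\pm g]$, and let $X^M$ be its truncation at $\pm M$. Then

$$
\mathbb E''(X-X^M)^2\le(\mathbb E'D^2)^{1/2}\big(\mathbb E'(X-X^M)^4\big)^{1/2}.
$$

This tends to zero as $M\to\infty$, uniformly in $n$ and $N$, and so does $\mathbb E'(X-X^M)^2$. By polarization, the expected conditional covariances of $\psi[f]$ and $\psi[g]$ under $\mathbb P'$ and $\mathbb P''$ differ by a quantity that tends to zero as $N\to\infty$, uniformly in $n$. Together with Eq. (E.8) and Eq. (E.10), this proves Eq. (E.7), and hence Eq. (E.6).

### E.4 Identification of the covariance

Let $\mathcal V$ be the set of $v\in H^1(U)$ such that

$$
\limsup_{K\to\infty}\limsup_{N\to\infty}\,(I_{K,N}-\mathcal E_{K,N})(v)=0 .
$$

The quadratic forms $I_{K,N}-\mathcal E_{K,N}$ are nonnegative by Eq. (E.4), so $\mathcal V$ is a linear space.

Let $u$ be affine, with positive and negative parts $u_\pm$. Since $u_+u_-=0$, Eq. (E.5) and Eq. (E.6) give

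$$
\begin{aligned}
\limsup_N\big[I_{K,N}(u_+)+I_{K,N}(u_-)\big]&=\limsup_N\big[I_{K,N}(u)+2I_{K,N}(u_+,u_-)\big]\\
&\le\frac{\mathcal D(u)}a=\frac{\mathcal D(u_+)+\mathcal D(u_-)}a .
\end{aligned}
$$

The right-hand side is the iterated limit of $\mathcal E_{K,N}(u_+)+\mathcal E_{K,N}(u_-)$. Hence $u_+\in\mathcal V$.

It follows that $\mathcal V$ contains every continuous piecewise linear function of $\xi\cdot x$, for every $\xi$. Its closure in $H^1(U)$ contains each $\cos(\xi\cdot x)$, and therefore every cosine polynomial.

Let $f$ be a non-zero cosine polynomial of mean zero, and let $v\in\mathcal V$. For large $N$, Eq. (E.3) gives

$$
\Big(\int fv\Big)^2\le\Big(C(f)+\frac{\|f\|_2^2}K\Big)I_{K,N}(v).
$$

Letting $N\to\infty$ and then $K\to\infty$, we obtain $a(\int fv)^2\le C(f)\,\mathcal D(v)$. Now let $v\to\sum_jf_je_j/\lambda_j$ in $H^1(U)$. Both $\int fv$ and $\mathcal D(v)$ tend to $\mathcal G(f)$, so $C(f)\ge a\mathcal G(f)$. With Eq. (E.1), this completes the proof. ∎

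## F Proofs of Theorem 1 and Corollary 1

**Theorem 1.** By Proposition 5, we may apply Proposition 3 with $h=0$ and any cosine polynomial $u$. Using Eq. (2.3), we obtain for every continuous $f$

$$
\mathbb E\big[e^{i(\phi-m)[f]}\mid y\big]\to e^{-a\mathcal G(f)/2}\quad\text{in }L^1. \tag{F.1}
$$

The conditional laws of any finite family of such averages are tight as random measures, and Eq. (F.1) identifies every limit point. This gives finite-dimensional weak convergence in probability. The unconditional fourth moments are bounded, so the conditional variances converge in $L^1$. This proves part 3.

For either $\psi=\phi-m$ or $\psi=m$, and uniformly in $n$,

$$
\mathbb E\sum_{|j|>N}\lambda_j^{-\alpha}\psi_j^2\le\frac s4\sum_{|j|>N}\lambda_j^{-\alpha}|j|^{-2}.
$$

The right-hand side tends to zero as $N\to\infty$. Finite-dimensional convergence therefore implies convergence on $H^{-\alpha}$, which proves part 1.

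For cosine polynomials $f$ and $g$, Eq. (F.1) gives

$$
\mathbb E\,e^{im[f]+i(\phi-m)[g]}=e^{-a\mathcal G(g)/2}\,\mathbb E\,e^{im[f]}+o(1).
$$

When $g=f$, the left-hand side tends to $e^{-s\mathcal G(f)/2}$. Hence $\mathbb Ee^{im[f]}\to e^{-(s-a)\mathcal G(f)/2}$. Substituting this back and using the tail bound proves part 2. ∎

**Corollary 1.** The mean square error of any estimator is at least $\mathbb E\operatorname{Var}(\phi[f]\mid y)$, which tends to $a\mathcal G(f)$. If $a>0$, the limit law in part 3 of Theorem 1 is continuous, so the conditional distribution functions converge uniformly, in probability. The largest posterior probability of an interval of length $2\delta$ then converges to that of the centred interval under the limit law. This proves part 1.

For part 2, note that $(\phi-m^{(\ell)})[f]=n^{-2}\langle\nabla G_{\Lambda_n}f^n,\rho\rangle$. If $f$ is a cosine polynomial, this equals $\langle\nabla h^n,\rho\rangle+o_{L^2}(1)$, where $h=\sum_{j\ne0}f_je_j/\lambda_j$. The leading term is a sum of $O(n^2)$ independent centred variables with third absolute moments $O(n^{-3})$. Its variance tends to $b_\ell\mathcal G(f)$ by Eq. (2.8), so Lyapunov's theorem applies. Since $\operatorname{Cov}(\rho)\le s\,\mathrm{Id}$, the approximation in Eq. (2.3) extends the conclusion to continuous $f$. ∎

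## References

Armstrong, S. N. and Smart, C. K. (2016). Quantitative stochastic homogenization of convex integral functionals. *Annales Scientifiques de l'École Normale Supérieure* 49, 423–481.

Bauerschmidt, R., Park, J. and Rodriguez, P.-F. (2024). The Discrete Gaussian model, I and II. *Annals of Probability* 52. arXiv:2202.02286 and arXiv:2202.02287.

Beurling, A. and Deny, J. (1958). Espaces de Dirichlet, I. Le cas élémentaire. *Acta Mathematica* 99, 203–224.

Buccheri, G., Bormetti, G., Corsi, F. and Lillo, F. (2026). Filtering and smoothing with score-driven models. arXiv preprint.

Dario, P. (2019). Quantitative homogenization of the disordered ∇φ model. *Electronic Journal of Probability* 24.

Dario, P., van Engelenburg, D. and Garban, C. (2026). The impact of disorder and non-convex interactions on delocalisation of height functions. arXiv:2604.24743.

Duminil-Copin, H., Kozlowski, K. K., Lammers, P. and Manolescu, I. (2026). Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. arXiv:2603.06268.

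Fröhlich, J. and Spencer, T. (1981). The Kosterlitz–Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. *Communications in Mathematical Physics* 81, 527–602.

Garban, C. and Sepúlveda, A. (2024). Statistical reconstruction of the GFF and KT transition. *Journal of the European Mathematical Society* 26, 639–694. arXiv:2002.12284.

Ghiglia, D. C. and Romero, L. A. (1994). Robust two-dimensional weighted and unweighted phase unwrapping that uses fast transforms and iterative methods. *Journal of the Optical Society of America A* 11, 107–117.

Karlin, S. and Rinott, Y. (1980). Classes of orderings of measures and related correlation inequalities. I. Multivariate totally positive distributions. *Journal of Multivariate Analysis* 10, 467–498.

Le Cam, L. (1960). Locally asymptotically normal families of distributions. *University of California Publications in Statistics* 3, 37–98.

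Masreliez, C. J. (1975). Approximate non-Gaussian filtering with linear state and observation relations. *IEEE Transactions on Automatic Control* 20, 107–110.

Nahum, A. and Jacobsen, J. L. (2025). Bayesian critical points in classical lattice models. arXiv:2504.01264.

OpenAI (2026). BKT universality for height and planar spin fields. Preprint, github.com/openai/math.

Robbins, H. (1956). An empirical Bayes approach to statistics. *Proceedings of the Third Berkeley Symposium on Mathematical Statistics and Probability* 1, 157–163.

Temkin, V., Weinstein, Z., Fan, R., Podolsky, D. and Altman, E. (2025). Charge-informed quantum error correction. arXiv:2512.22119.
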